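\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\calA}{{\mathcal A}}
\newcommand{\calE}{{\mathcal E}}
\newcommand{\calF}{{\mathcal F}}
\newcommand{\calG}{{\mathcal G}}
\newcommand{\calL}{{\mathcal L}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\calP}{{\mathcal P}}
\newcommand{\calQ}{{\mathcal Q}}
\newcommand{\ft}{{\mathfrak t}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Operad}{Operads}
\DeclareMathOperator{\WBimod}{Wbimod}
\DeclareMathOperator{\Tw}{Tw}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
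\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Homology spheres and the little 3-discs operad]{Homology spheres and automorphisms of the little 3-discs operad}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every integral homology 3-sphere determines a 3-parameter family of derived automorphisms of the little 3-discs operad. For the rationalized operad this identifies the third homotopy group of the automorphism space with the finite type completion of the monoid of homology spheres.
\end{abstract}

\maketitle
\sloppy

\section{Introduction}\label{s:intro}

Let $E_3$ be the operad of little 3-discs and let $\Aut(E_3)$ be its space of derived automorphisms. Dwyer and Hess~\cite{DH} and Turchin~\cite{Tu1} proved that spaces of operad morphisms out of the associative operad are double deloopings of spaces of weak bimodule morphisms. By the higher-dimensional version of this theorem~\cite{BW,DT}, the space $\Omega^4\Aut(E_3)$ consists of the derived self-maps of the weak bimodule formed by the configuration spaces of $\R^3$. This interprets $\pi_i\Aut(E_3)$ for $i\geq4$. In this paper we show that the next group, $\pi_3\Aut(E_3)$, contains the rational theory of finite type invariants of homology 3-spheres. By a \emph{homology sphere} we always mean an oriented integral homology 3-sphere.

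\begin{theorem}\label{t:class}
Every homology sphere $\Sigma$ has a canonical class
\[
Z(\Sigma)\in\pi_3\Aut(E_3),
\]
and $Z(\Sigma\#\Sigma')=Z(\Sigma)+Z(\Sigma')$.
\end{theorem}

The construction is integral, and uses neither differential forms nor an associator. To see what it detects we pass to the rationalized operad. By Fresse, Turchin and Willwacher~\cite{FTW,FW2},
\begin{equation}\label{eq:pi}
\pi:=\pi_3\Aut(E_3^\Q)\cong\prod_{m\geq1}\calA^c_m,
\end{equation}
where $\calA^c_m$ is the rational vector space of connected trivalent graphs with $2m$ vertices modulo the AS and IHX relations. Put $\pi^{>n}=\prod_{m>n}\calA^c_m$. We say that an invariant of homology spheres has \emph{degree} $\leq n$ if it has order $\leq3n$ in the sense of Ohtsuki~\cite{Oh}. In characteristic zero this is the same as degree $\leq 2n$ in the sense of Goussarov and Habiro~\cite{GGP}.

\begin{theorem}\label{t:main}
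For every $n\geq1$ the classes $Z(\Sigma)$ span $\pi/\pi^{>n}$. Composition with $Z$ is an isomorphism from the dual of $\pi/\pi^{>n}$ onto the space of additive rational invariants of degree $\leq n$. Two homology spheres have the same image in $\pi/\pi^{>n}$ if and only if all their rational invariants of degree $\leq n$ agree.
\end{theorem}

Thus $\pi_3\Aut(E_3^\Q)$ is the rational completion of the monoid of homology spheres. This has consequences on both sides. Denote by $Z_N(\Sigma)$ the restriction of $Z(\Sigma)$ to the operations of arity $1,\ldots,N$. It is constructed from configurations of at most $N$ points.

\begin{theorem}\label{t:conseq}
\textup{(i)} The class $Z_{n+1}(\Sigma)$, taken modulo torsion, determines all rational invariants of $\Sigma$ of degree $\leq n$. Conversely, $Z_N\otimes\Q$ has degree $\leq2N-2$.

\textup{(ii)} The image of $\pi_3\Aut(E_3)\to\pi_3\Aut(E_3^\Q)$ spans a dense subspace and contains an infinite product of copies of $\Z$. In particular $\pi_3\Aut(E_3)$ has uncountable rank.
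\end{theorem}

In comparison with (i), the configuration space integrals of degree $n$ use $2n$ points. The number $n+1$ is the one that appears for knots in the conjecture of Budney, Conant, Scannell and Sinha~\cite{BCSS}. Concerning (ii), Krannich and Kupers~\cite{KK1} proved by an indirect argument that $O(3)\to\Aut(E_3)$ is not an equivalence. To our knowledge no class in~\eqref{eq:pi}, other than those coming from $O(3)$, was known to lift to $\Aut(E_3)$. We do not settle the torsion questions, namely whether the torsion part of $Z_N$ is of finite type, and whether $Z$ determines the finite type invariants with finite coefficients.

The construction, given in Part~\ref{part1}, rests on one observation. Let $M$ be $\Sigma$ minus a point, and let $C_M(k)$ be the compactified space of configurations of $k$ points in $M$. One facet of $C_M(k)$ describes the collision of all $k$ points, and because $M$ is acyclic this facet carries all the homology of $C_M(k)$. By duality, a map to a simply connected space which is given on all the \emph{other} facets extends to $C_M(k)$, uniquely up to a contractible choice. We take the operad itself as the target and extend one arity at a time. The values that appear on the total collision facets form a family of operad morphisms parametrized by $\Sigma$, and this family is $Z(\Sigma)$.

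In Part~\ref{part2} we compare $Z$ with the Kontsevich--Kuperberg--Thurston invariant. We introduce a quotient $\calQ_n$ of $E_3^\Q$, in which the space of $k$-ary operations is replaced by a Postnikov section whose height decreases with $k$. A weight argument shows that $\calQ_n$ is too small to see $\pi^{>n}$. An argument with Stokes' theorem shows that it is large enough to see the integrals of degree $n$. Theorem~\ref{t:main} follows by counting dimensions.

Several of the ideas come from earlier work. The extension of maps over facets, arity by arity and without nullary operations, follows~\cite[Part~1]{Tu1} and~\cite{Tu2}. For $M=\R^3$ our contractibility statement is a form of the Alexander trick for configuration categories of Boavida de Brito and Weiss~\cite{BW}, see also~\cite{KK2}. The integrals and their relation to graph complexes are due to Kontsevich~\cite{Ko}. Campos and Willwacher~\cite{CW} showed that these integrals determine real models of configuration spaces, and Willwacher~\cite{Wi} classified rational modules of configuration space type by graph complexes. Chen~\cite{Ch} and Lin and Xie~\cite{LX} studied how Kontsevich's classes depend on the topology of configuration spaces. Weight arguments were applied to the tower for knots in~\cite{BH}.

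\section{The Fulton--MacPherson operad and configuration spaces}\label{s:FM}

We work with simplicial sets, and a manifold stands for its singular complex. A union of facets of a manifold with corners stands for the union of their singular complexes. Operads are symmetric and indexed by finite sets. They have no operations of arity zero, and only the identity in arity one. We write $\Map_{\Sigma_k}$ for spaces of maps equivariant for the symmetric group.

\subsection{Tower associated to $\Operad(\calF,\calP)$}\label{ss:tower}
Let $\calF$ be the Fulton--MacPherson operad of $\R^3$~\cite{GJ,Sa}. For $k\geq2$, $\calF(k)$ is a compact manifold with corners of dimension $3k-4$, whose interior is $\Conf_k(\R^3)$ modulo translations and dilations. It is simply connected, its homology lies in even degrees $\leq2k-2$, and the symmetric group acts freely on it. The facets of $\calF(S)$ are the images of the compositions
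\[
\circ_T\colon\calF(S/T)\times\calF(T)\to\calF(S),\qquad T\subsetneq S,\quad|T|\geq2.
\]
The operad $\calF$ is a cellular cofibrant model of $E_3$ without its nullary operation. Omitting this operation does not change the space of derived endomorphisms, and every endomorphism is an equivalence~\cite[Theorems A and B]{HKK}. Hence
\[
\Aut(E_3)\simeq\Operad(\calF,\calF).
\]

For an operad $\calP$ of Kan complexes, let $\Operad_N(\calF,\calP)$ be the space of morphisms defined in arities $\leq N$. We allow $N=\infty$. The map from the stage $k$ to the stage $k-1$ is a pullback of the fibration
\[
\Map_{\Sigma_k}(\calF(k),\calP(k))\to\Map_{\Sigma_k}(\partial\calF(k),\calP(k)).
\]
Call a space $Y$ \emph{local} if $\Map(-,Y)$ sends integral homology equivalences to weak equivalences. Simply connected spaces are local, and so are homotopy limits of local spaces. Since the actions on $\calF(k)$ are free, the equivariant mapping spaces above are homotopy fixed points. It follows that $\Operad_N(\calF,\calP)$ is local whenever all $\calP(k)$ are simply connected.

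\subsection{Weak bimodule $C_M$}\label{ss:CM}
Let $\Sigma$ be a homology sphere and $M=\Sigma\setminus\{\infty\}$. Identify the end of $M$ with the end of $\R^3$. Up to homotopy, $M$ has a unique framing which is standard near infinity and has Pontryagin number zero~\cite[Section~1.5]{Les1}. We always use this framing.

Let $C_M(S)$ be the Axelrod--Singer compactification of $\Conf_S(M)$, in which points may also escape to infinity~\cite{AS,Les1}. It is a compact orientable manifold with corners of dimension $3|S|$ with a free action of the symmetric group, and $C_M(\emptyset)$ is a point. Put $T_*=T\sqcup\{*\}$. The facets are of two kinds:
\begin{align*}
R_T&=C_M(S/T)\times\calF(T),&&T\subset S,\quad|T|\geq2,\\
L_T&=\calF(T_*)\times C_M(S\setminus T),&&T\subset S,\quad|T|\geq1.
\end{align*}
On $R_T$ the points of $T$ collide, and the framing gives the product structure. On $L_T$ they escape to infinity, and $*$ represents the rest of $M$. We write points of these facets as $x\circ_Ty$ and $y\circ_*x$. These operations make $C_M$ a weak bimodule over $\calF$ in the sense of~\cite{Tu1}. For $i\in S$ let $p_i\colon C_M(S)\to C_M(1)$ be the position of the $i$-th point. The manifold $C_M(1)$ is acyclic, with boundary $\calF(\{1,*\})=S^2$.

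For $|S|=k\geq2$ we call $R_S=C_M(1)\times\calF(k)$ the \emph{big facet}. Let $\partial'C_M(k)$ be the union of all the other facets.

\begin{lemma}\label{l:acyclic}
For $k\geq2$, the inclusions of the big facet and of $\partial'C_M(k)$ in $C_M(k)$ are both homology equivalences.
\end{lemma}

\begin{proof}
Let $U\cong\R^3$ be a chart in $M$. By Poincar\'e duality the open inclusion $U^k\subset M^k$ is an isomorphism on compactly supported cohomology. Stratify both spaces by the number of distinct coordinates. The strata are disjoint unions of configuration spaces. By induction on $k$ and the five lemma, $\Conf_k(U)\subset\Conf_k(M)$ is an isomorphism on compactly supported cohomology, and so on homology. Up to homotopy this map is the inclusion $\{p\}\times\calF(k)\subset C_M(k)$. As $C_M(1)$ is acyclic, the first claim follows. The second follows from Lefschetz duality:
\[
H_i(C_M(k),\partial'C_M(k))\cong H^{3k-i}(C_M(k),R_S)=0.\qedhere
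\]
\end{proof}

\part{The class of a homology sphere}\label{part1}

\section{Delooping for a homology disc}\label{s:deloop}

Let $\iota\colon\calF\to\calP$ be a morphism to an operad of simply connected Kan complexes. After adding a point $pt$ in arity zero, $\calP$ becomes a weak bimodule over $\calF$. The actions are defined through $\iota$, and $y\circ_*pt$ is obtained by forgetting the point $*$ in $y$ and then applying $\iota$. For the statements in arities $\leq N$ it is enough that $\calP$ be an $N$-truncated operad.

\begin{definition}\label{d:twisted}
Let $f=\bigl(f_S\colon C_M(S)\to\calP(S)\bigr)_{|S|\leq N}$ be an equivariant family of maps, and let
\[
\varphi_S\colon C_M(1)\times\calF(S)\to\calP(S)
\]
be the restriction of $f_S$ to the big facet. We call $f$ a \emph{twisted map} if
\begin{align}
f(x\circ_Ty)&=f(x)\circ_T\varphi_T(p_T(x),y),\label{eq:R}\\
f(y\circ_*x)&=y\circ_*f(x)\label{eq:L}
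\end{align}
on all facets. Here $p_T$ is the position of the point $T\in S/T$. The space of twisted maps is denoted by $\Tw_N(M,\calP)$.
\end{definition}

On the big facet the condition~\eqref{eq:R} is empty. On its intersections with the other facets, the conditions say exactly that each $\varphi(p,-)$ is a morphism of operads, and that $\varphi(p,-)=\iota$ for $p\in\partial C_M(1)$. So $f\mapsto\varphi$ is a map
\begin{equation}\label{eq:Phi}
\Tw_N(M,\calP)\to\Phi_N:=\Map\bigl((C_M(1),\partial),(\Operad_N(\calF,\calP),\iota)\bigr).
\end{equation}

\begin{theorem}\label{t:deloop}
Let $1\leq N\leq\infty$.

\textup{(i)} The space $\Tw_N(M,\calP)$ is contractible.

\textup{(ii)} The map~\eqref{eq:Phi} is a fibration. Its fiber over the constant map is the space $\WBimod_N(C_M,\calP)$ of morphisms of $N$-truncated weak bimodules.

\textup{(iii)} A map $\rho\colon C_M(1)\to D^3$ which is the identity on the boundary induces an equivalence $\Omega^3\Operad_N(\calF,\calP)\simeq\Phi_N$.
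\end{theorem}

\begin{proof}
(i) The space $\Tw_1$ is a point. Given a twisted map in arities $<k$, the formulas~\eqref{eq:R} and~\eqref{eq:L} prescribe $f_k$ on each facet other than the big one. We check that the prescriptions agree where two facets meet. The facets $R_T$ and $R_U$ meet when $T$ and $U$ are disjoint or nested. In the first case the two insertions commute. In the second we use that $\varphi(p,-)$ is a morphism of operads in arities $<k$. The facets $R_T$ and $L_U$ meet when $T\subset U$ or $T\cap U=\emptyset$. In the first case $p_T$ lies on $\partial C_M(1)$, where $\varphi=\iota$. The second case, and the case of two facets $L_T$ and $L_U$, follow from associativity in $\calP$.

Therefore $\Tw_k\to\Tw_{k-1}$ is a pullback of
\[
\Map_{\Sigma_k}(C_M(k),\calP(k))\to\Map_{\Sigma_k}(\partial'C_M(k),\calP(k)).
\]
This is a trivial fibration by Lemma~\ref{l:acyclic}, because $\calP(k)$ is local and the actions on the sources are free.

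(ii) A point of $\Tw_{k-1}\times_{\Phi_{k-1}}\Phi_k$ prescribes $f_k$ on the whole boundary of $C_M(k)$. So the map from $\Tw_k$ to this fiber product is a pullback of the restriction to $\partial C_M(k)$, and is a fibration. The claim follows by induction and passage to the limit. When $\varphi$ is constant, \eqref{eq:R} and~\eqref{eq:L} are the equations of a morphism of weak bimodules.

(iii) The map $\rho$ is a homology equivalence, and $\Operad_N(\calF,\calP)$ is local.
\end{proof}

\begin{definition}
Take $\calP=\calF$ and $\iota=\id$. By Theorem~\ref{t:deloop}, the image of~\eqref{eq:Phi} lies in one component of $\Phi_N$, which defines an element
\[
Z_N(\Sigma)\in\pi_3\Operad_N(\calF,\calF).
\]
We put $Z=Z_\infty$.
\end{definition}

The map $\rho$ is unique up to homotopy relative to the boundary. The chart at infinity and the framing are unique up to deformation, and the proof of Theorem~\ref{t:deloop} applies equally to a family parametrized by an interval. So $Z_N(\Sigma)$ depends only on $\Sigma$. Twisted maps can be composed with morphisms of the target. Hence for a general $\calP$ the component of $\Phi_N$ singled out by~\eqref{eq:Phi} is $\iota_*Z_N(\Sigma)$. By (ii), \emph{every} point of this component comes from a twisted map.

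\begin{remark}
Theorem~\ref{t:deloop} shows that $\WBimod_N(C_M,\calP)$ is non-empty if and only if $\iota_*Z_N(\Sigma)=0$, and that it is then equivalent to $\Omega^4\Operad_N(\calF,\calP)$. For $\Sigma=S^3$ this is the usual delooping.
\end{remark}

\section{Connected sums}\label{s:sum}

\begin{proof}[Proof of Theorem~\ref{t:class}]
It remains to prove additivity. We construct a twisted map for $\Sigma\#\Sigma'$ out of twisted maps $f$ and $f'$ for $\Sigma$ and $\Sigma'$, with target $\calF$. Write $M=M_0\cup\{|x|\geq1\}$, where $M_0$ is compact and the framing is standard near $\{|x|\geq1\}$, and do the same for $M'$. By Theorem~\ref{t:deloop}~(ii) we may assume that $\varphi=\id$ outside $M_0$ and that $\varphi'=\id$ outside $M_0'$.

Let $W$ be $\R^3$ minus two open unit balls with disjoint closures and centers $a$, $a'$. The punctured connected sum is
\[
M''=M_0\cup(S^2\times[0,1])\cup W\cup(S^2\times[0,1])\cup M_0'.
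\]
The second coordinate on each neck, called the height, is the logarithm of the radius. A translation of the height is thus a dilation and preserves the framing up to a positive factor, which does not affect the structure of $C_M$. The framings of the pieces give the preferred framing of $M''$, because Pontryagin numbers add.

Fix a homeomorphism $\lambda\colon[0,1]\to[0,\infty]$ with $\lambda(u)=u$ for $u\leq\frac12$. Let $x\in\Conf_S(M'')$. In each neck, the heights of the points of $x$ divide $[0,1]$ into gaps. Let $\ell\geq1/(|S|+1)$ be the greatest length of a gap in that neck. Stretch each gap of length $s$ to length $\ell\cdot\lambda(s/\ell)$. The longest gaps become infinite. Choose an infinite gap in each neck and cut there. The points on the side of $M_0$ form $x_1\in C_M(S_1)$, and those on the side of $M_0'$ form $x_2\in C_{M'}(S_2)$. The remaining points, together with $a$ and $a'$, form $y\in\calF(S_0\sqcup\{a,a'\})$. If there are further infinite gaps, these configurations lie on the corresponding facets. Put
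\[
f''(x)=\bigl(y\circ_af(x_1)\bigr)\circ_{a'}f'(x_2)\in\calF(S),
\]
where composing with $pt$ means forgetting a point.

Moving a cut to another infinite gap replaces a pair $(y\circ_au,\,x_1)$ by $(y,\,u\circ_*x_1)$. By~\eqref{eq:L} this does not change $f''(x)$. Locally, the formula is continuous on each of the finitely many closed sets where a given pair of gaps is longest. Hence $f''$ is continuous.

Gaps of length $\leq\ell/2$ are not stretched. So a small cluster of points is moved by a single dilation, and nothing changes near infinity. It follows that $f''$ extends to $C_{M''}(S)$ and satisfies~\eqref{eq:L}. It also satisfies~\eqref{eq:R}, with $\varphi''$ equal to $\varphi$ on $M_0$, to $\varphi'$ on $M_0'$, and to the identity elsewhere. This family represents $Z(\Sigma)+Z(\Sigma')$.
\end{proof}

\part{Comparison with finite type invariants}\label{part2}

In this part the targets are rational or real operads, so that maps into them are flat connections. Section~\ref{s:weights} gives an upper bound for the information retained by the operad $\calQ_n$, and Section~\ref{s:integrals} gives a lower bound. In Section~\ref{s:proofs} we show that the two bounds meet.

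\section{The rational operad and its weights}\label{s:weights}

\subsection{Operads $\calF^\Q$ and $\calQ_n$}
Let $\ft(S)$ be the graded Drinfeld--Kohno Lie algebra over $\Q$. It has generators $t_{ij}=-t_{ji}$ of homological degree one, and relations $[t_{ij},t_{kl}]=0$ and $[t_{ij},t_{ik}+t_{jk}]=0$ for distinct indices. Its part $\ft^L(S)$ spanned by brackets of \emph{length} $L$ lies in degree $L$. The Lie morphisms
\[
\ft(S/T)\oplus\ft(T)\to\ft(S),\qquad t_{iT}\mapsto\sum_{j\in T}t_{ij},
\]
which fix the other generators, define an operad structure. We omit them from the notation.

Let $\calF^\Q(S)$ be the Sullivan realization of the Chevalley--Eilenberg algebra $C^*(\ft(S))$. A map $X\to\calF^\Q(S)$ is a flat connection $\theta=\sum_L\theta^L$, where $\theta^L$ is a piecewise polynomial $(L+1)$-form on $X$ with values in $\ft^L(S)$. Operadic composition is the sum of connections. We use two known results.

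\smallskip
(a) \emph{Formality} \cite[Chapter~II.14]{Fr}, \cite{FW1}. The algebra $C^*(\ft(k))$ has the cohomology of $\calF(k)$. There is a morphism of operads $\iota\colon\calF\to\calF^\Q$ which is a rational equivalence and commutes with the maps forgetting points.

\smallskip
(b) \emph{Automorphisms} \cite[Theorem~A]{FW2}, \cite{FTW}. As a simplicial monoid, $\Aut(\calF^\Q)$ is equivalent to $\Q^\times\ltimes Z_\bullet(\mathsf{GC}^2_3)$, where the second factor is the exponential group of Kontsevich's graph complex. The first factor records the action on the second cohomology in arity two, and $u\in\Q^\times$ multiplies a graph of loop order $g$ by $u^g$. The homology of $\mathsf{GC}_3^2$ in degree three is the right-hand side of~\eqref{eq:pi}, and $\calA^c_m$ has loop order $m+1$.

\smallskip
For $2\leq k\leq2n$ put
\[
\fq(k)=\ft(k)\Big/\bigoplus_{L>2n+2-k}\ft^L(k).
\]
The bound on the length decreases with the arity, so the compositions descend to $\fq$. The realizations of the algebras $C^*(\fq(k))$ form a $2n$-truncated operad $\calQ_n$ of simply connected spaces, which receives a morphism from $\calF^\Q$.

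\subsection{Weights}
The rule $t_{ij}\mapsto2t_{ij}$ defines an automorphism $\alpha$ of $\calF^\Q$ and of $\calQ_n$. Let $\Psi$ be the automorphism of $\pi$ given by conjugation, $h\mapsto\alpha h\alpha^{-1}$. We call $w$ a \emph{weight} of a finite-dimensional space with an action of $\Psi$ if $2^w$ is an eigenvalue.

\begin{lemma}\label{l:weights}
Let $\calP$ be $\calF^\Q$ or $\calQ_n$. The spaces $\pi_3\Operad_k(\calF,\calP)$ are finite-dimensional and carry actions of $\Psi$, compatible with each other and with the action on $\pi$. On the kernel of
\[
\pi_3\Operad_k(\calF,\calP)\to\pi_3\Operad_{k-1}(\calF,\calP)
\]
all eigenvalues have the form $2^w$ with $k\leq w\leq2k-1$. If $\calP=\calQ_n$, then also $w\leq n+1$.
\end{lemma}

\begin{proof}
Factor $\iota$ as a sequence of cell attachments $\calF\to\calO$ followed by a trivial fibration $\calO\to\calF^\Q$. Lift $\alpha$ to $\tilde\alpha\colon\calO\to\calO$. Let $\partial\calO(k)$ be the subspace of decomposable operations.

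In each simplicial degree $\calO$ is a free operad. So $\partial\calO(k)$ is covered by the subspaces $\calO(S/T)\times\calO(T)$, and their non-empty intersections are the products indexed by trees. This gives a natural spectral sequence converging to $H_*(\calO(k),\partial\calO(k);\Q)$. Its first page is the bar construction of the Poisson operad $H_*(\calO;\Q)$, where a tree with $s$ inner edges is shifted by $s$. The Poisson operad is Koszul~\cite{GJ}, so only the terms with $s=k-2$ survive. Thus the relative homology lies in degrees
\[
k-2+2j,\qquad0\leq j\leq k-1,
\]
where $2j$ is the total degree of the homology classes at the vertices. The map $\tilde\alpha$ acts there by $2^j$. The same spectral sequence shows that $(\calF(k),\partial)\to(\calO(k),\partial)$ is a rational homology equivalence. Hence we may replace $\calF$ by $\calO$ in the whole tower.

The self-map $h\mapsto\alpha^{-1}h\tilde\alpha$ of the tower $\Operad_\bullet(\calO,\calP)$ fixes the base point and gives the action of $\Psi^{-1}$. The $k$-th fiber of the tower is the space of equivariant maps $\calO(k)\to\calP(k)$ prescribed on $\partial\calO(k)$. The quotients of $\ft(k)$ by length form an $\alpha$-invariant Postnikov tower of $\calP(k)$, with $\pi_{L+1}=\ft^L(k)$. So $\pi_3$ of the fiber has a finite invariant filtration by subquotients of
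\[
\bigl(H^{L-2}(\calO(k),\partial\calO(k);\Q)\otimes\ft^L(k)\bigr)^{\Sigma_k}.
\]
Such a term vanishes unless $L=k+2j$ with $0\leq j\leq k-1$, and then its weight is $L-j=k+j$. For $\calQ_n$ only the lengths $L\leq2n+2-k$ occur, which means $k+j\leq n+1$.
\end{proof}

\begin{proposition}\label{p:weights}
\textup{(i)} The map $\pi\to\pi_3\Operad_{2n}(\calF,\calQ_n)$ vanishes on $\pi^{>n}$.

\textup{(ii)} The kernel $\pi_{(N)}$ of $\pi\to\pi_3\Operad_N(\calF,\calF^\Q)$ satisfies
\[
\pi^{>2N-2}\subset\pi_{(N)}\subset\pi^{>N-1}.
\]
\end{proposition}

\begin{proof}
The higher homotopy groups of the stages are finite-dimensional, so there is no $\lim^1$ term and $\pi=\lim_N\pi_3\Operad_N(\calF,\calF^\Q)$. By (b), $\Psi$ preserves the filtration by the subspaces $\pi^{>m}$. The graph complex raises loop order, so $\Psi$ acts on the graded piece $\calA^c_m$ by $2^{\pm(m+1)}$, with a sign independent of $m$. The sign is positive, since by Lemma~\ref{l:weights} the operator $\Psi-2^{-2}$ is invertible on $\pi$.

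The characteristic polynomial $q$ of $\Psi$ on the target in (i) has only roots $2^w$ with $w\leq n+1$. So $q(\Psi)$ is invertible on every graded piece of $\pi^{>n}$, and hence on $\pi^{>n}$ by completeness. Since it is zero on the target, (i) follows. The first inclusion in (ii) is proved in the same way, the weights of the target being at most $2N-1$.

Finally, $\pi_{(N)}$ is a limit of finite-dimensional spaces whose weights are at least $N+1$. The operator $\prod_{w=2}^N(\Psi-2^w)$ is therefore invertible on $\pi_{(N)}$. It maps $\pi$ into $\pi^{>N-1}$, which gives the second inclusion.
\end{proof}

\section{Configuration space integrals}\label{s:integrals}

Let $\omega$ be the rotation invariant form of volume one on $S^2=\calF(2)$, and let $\omega_{ij}=-\omega_{ji}$ be its pullbacks to $\calF(S)$. A \emph{propagator} is a closed antisymmetric 2-form $\omega_M$ on $C_M(2)$ which restricts to $\omega_{12}$ on $R_{\{1,2\}}$ and $L_{\{1,2\}}$, to $\omega_{1*}$ on $L_{\{1\}}$, and to $\omega_{*2}$ on $L_{\{2\}}$. Propagators exist. The Kontsevich--Kuperberg--Thurston invariant is
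\[
I_n(\Sigma)=\sum_\Gamma\frac{[\Gamma]}{|\Aut\Gamma|}\int_{C_M(2n)}\bigwedge_{ij\in E(\Gamma)}p_{ij}^*\omega_M,
\]
see~\cite[Section~1.4]{Les1}. The sum is over trivalent graphs with $2n$ vertices and no edge from a vertex to itself. It takes values in the real space $\calA_n$ of all trivalent graphs with $2n$ vertices modulo AS and IHX. The aim of this section is the following result.

\begin{proposition}\label{p:integrals}
The invariant $I_n(\Sigma)$ is determined by the image of $Z(\Sigma)$ in $\pi_3\Operad_{2n}(\calF,\calQ_n)$.
\end{proposition}

In this section we use smooth singular simplices, which changes no homotopy types. We write $\calE(X)$ for the algebra of compatible families of real smooth forms on the simplices of $X$. We replace $\fq$ by $\fq\otimes\R$, and $\calQ_n$ by the operad $\calQ$ of flat connections with such coefficients. There is a morphism $\calQ_n\to\calQ$, so it suffices to prove the proposition for $\calQ$.

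\subsection{A normal form for twisted maps}
For a simplicial set $Y$, let $\fg(Y)$ be the space of equivariant families
\[
b_S\in\calE(Y\times\calF(S))\otimes\fq(S),\qquad2\leq|S|\leq2n,
\]
such that $b_S$ restricts to $b_{S/T}+b_T$ on each facet. It is a nilpotent differential graded Lie algebra, graded by form degree minus length. Its Maurer--Cartan elements are the maps $Y\to\Operad_{2n}(\calF,\calQ)$, and gauge equivalent elements are homotopic.

Let $\theta\in\fg(pt)$ represent $\iota$. By (a), its part of length one is $\sum_{i<j}\omega'_{ij}t_{ij}$, where $\omega'$ is a closed antisymmetric form generating $H^2(S^2)$. After rescaling the $t_{ij}$ we have $\omega'-\omega=d\eta$ with $\eta$ antisymmetric. A gauge transformation by $\sum\eta_{ij}t_{ij}$ now lets us assume that
\[
\theta^1=\sum_{i<j}\omega_{ij}t_{ij}.
\]

Fix a smooth 2-form $v$ on $D^3$ which restricts to $\omega$ on the boundary. Then $dv$ generates $H^3(D^3,\partial)$.

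\begin{lemma}\label{l:beta}
Every class in $\pi_3\Operad_{2n}(\calF,\calQ)$ is represented by a connection $\theta+dv\wedge\beta$, where $\beta\in\fg(pt)$ has degree $-2$ and $d\beta+[\theta,\beta]=0$.
\end{lemma}

\begin{proof}
Let $\fg(D^3,\partial)$ consist of the families vanishing over $\partial D^3$, with the differential twisted by $\theta$. Its Maurer--Cartan elements are the based maps in question. It contains the abelian subalgebra $dv\wedge\fg(pt)$. Filter both by length, so that the twisting disappears on the associated graded complexes. Filter further by arity. The inclusion becomes the $\Sigma_k$-invariant part of
\[
dv\wedge\calE(\calF(k),\partial)\otimes\fq(k)\subset\calE(D^3\times\calF(k),\partial)\otimes\fq(k),
\]
which is a quasi-isomorphism by the K\"unneth formula. By the Goldman--Millson theorem~\cite{DR}, a filtered quasi-isomorphism of nilpotent differential graded Lie algebras is bijective on gauge classes of Maurer--Cartan elements.
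\end{proof}

Fix such a $\beta$, and let $\Sigma$ be any homology sphere whose class it represents. We have to compute $I_n(\Sigma)$ from $\beta$. Note that $\beta^1=0$ for degree reasons. Choose $\rho$ to be smooth and put $v_M=\rho^*v$.

\begin{lemma}\label{l:normal}
There is a twisted map $f\in\Tw_{2n}(M,\calQ)$ with
\[
\varphi=\theta+dv_M\wedge\beta,\qquad f^1=\sum_{i<j}(p_{ij}^*\omega_M)\,t_{ij}.
\]
\end{lemma}

\begin{proof}
A twisted map with this $\varphi$ exists by Theorem~\ref{t:deloop}. Since $\beta^1=0$, the families $f^1$ and $\sum(p_{ij}^*\omega_M)t_{ij}$ are both closed and satisfy the same conditions~\eqref{eq:R} and~\eqref{eq:L}. So their difference is a closed 2-form in the complex of equivariant families $b_S\in\calE(C_M(S))\otimes\ft^1(S)$ which restrict to $b_{S/T}$ on $R_T$ and to $b_{S\setminus T}$ on $L_T$. Filter this complex by arity. It has no cohomology in form degree two, because by Lemma~\ref{l:acyclic}
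\[
H^2(C_M(k),\partial)\cong H_{3k-2}(C_M(k))=0.
\]
Hence the difference is $db$ for such a family $b$. Apply the gauge transformation by $b$ to $f$. The images of the two summands in an operadic composition of $\fq$ commute, so this preserves~\eqref{eq:R}, \eqref{eq:L} and $\varphi$.
\end{proof}

\subsection{Weak bimodule associated to $\beta$}
We now construct a target for the chains of $C_M$ which depends on $\beta$ but not on $M$. For $|S|\leq2n$ put
\[
K(S)=C^*(\fq(S))\otimes\bigotimes_{i\in S}\Lambda(v_i,dv_i).
\]
Here $\Lambda(v_i,dv_i)$ is the free graded commutative algebra on a generator $v_i$ of degree two and its differential, and $\fq(S)=0$ for $|S|\leq1$. In particular $K(\emptyset)=\R$. Let $\Theta_S\in K(S)\otimes\fq(S)$ be the universal flat connection. A morphism out of $K(S)$ is determined by the images of $\Theta_S$ and of the $v_i$. Define a right coaction $K(S)\to K(S/T)\otimes\calE(\calF(T))$ by
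\[
\Theta_S\mapsto\Theta_{S/T}+\theta_T+dv_T\wedge\beta_T,\qquad v_i\mapsto v_T\quad(i\in T),
\]
and a left coaction $K(S)\to\calE(\calF(T_*))\otimes K(S\setminus T)$ by
\[
\Theta_S\mapsto\theta_{T_*}+\Theta_{S\setminus T},\qquad v_i\mapsto\omega_{i*}\quad(i\in T).
\]
The other $v_i$ are unchanged. For $T=S$, the term $\theta_{T_*}$ in the left coaction means the pullback of $\theta_S$ along the map forgetting $*$.

These coactions satisfy the duals of the weak bimodule axioms, because $\theta$ and $\beta$ belong to $\fg(pt)$ and the left coaction sends $dv_i$ to zero for $i\in T$. By integrating over chains of $\calF$, the graded dual $K^\vee$ becomes a truncated weak bimodule over the operad $C_*\calF$ of real chains.

Let $f$ be as in Lemma~\ref{l:normal}. The assignments $\Theta_S\mapsto f_S$ and $v_i\mapsto p_i^*v_M$ define maps $K(S)\to\calE(C_M(S))$. They respect the coactions by~\eqref{eq:R} and~\eqref{eq:L}. Integration gives a morphism of truncated weak bimodules
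\begin{equation}\label{eq:toK}
f_*\colon C_*C_M\to K^\vee.
\end{equation}

\subsection{Fundamental chains}
We express Stokes' theorem through the deformation complex of the shifted homotopy Lie operad. A morphism from that operad to $C_*\calF$ is a sequence $c$ of antisymmetric chains $c_k\in C_{3k-4}\calF(k)$, $k\geq2$, satisfying $\partial c+c\circ c=0$. We take for $c_2$ a fundamental cycle of $S^2$. The obstruction to finding $c_k$ lies in $H_{3k-5}(\calF(k))$. It vanishes for $k=3$ by the Jacobi identity, and the group is zero for $k\geq4$. Fix such a $c$.

For a weak bimodule $B$ over $C_*\calF$, the deformation complex is
\[
\calL(B)=\prod_{0\leq k\leq2n}(B(k)\otimes\mathrm{sgn})^{\Sigma_k},\qquad D=\partial+[c,-].
\]
An element of $B(k)$ of degree $d$ has degree $d-3k$ in $\calL(B)$. The bracket is the signed sum of all left and right actions of $c$. The complex is functorial in $B$.

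There is a cycle $m=(m_k)$ of degree zero in $\calL(C_*C_M)$ with $m_0=pt$, because the successive obstructions lie in $H_{3k-1}(C_M(k))=0$. The chains $c_k$ and $m_k$ are cycles relative to the boundary. Looking at one facet, we see by induction that they are non-zero multiples of fundamental chains. For $m_k$ we may use the facet $L_S=\calF(S_*)$, so the multiple does not depend on $M$.

The complex $\calL(K^\vee)$ is dual to
\[
\mathcal K=\bigoplus_{0\leq k\leq2n}(K(k)\otimes\mathrm{sgn})_{\Sigma_k}.
\]
The differential of $\mathcal K$ is $D^*=d+\delta$, where $\delta$ applies a coaction and integrates over some $c_j$. Thus $\delta$ lowers the arity.

Let $e_{ij}\in C^*(\fq)$ be the generator dual to $t_{ij}$. A monomial in the $e_{ij}$ is a graph. For a linear form $W\colon\calA_n\to\R$ put
\[
\gamma_W=\sum_\Gamma\frac{W(\Gamma)}{|\Aut\Gamma|}\prod_{ij\in E(\Gamma)}e_{ij}\in(K(2n)\otimes\mathrm{sgn})_{\Sigma_{2n}},
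\]
with the same orientation conventions as in $I_n$. By Lemma~\ref{l:normal},
\begin{equation}\label{eq:pairing}
\langle\gamma_W,f_*m\rangle=\varepsilon\cdot W(I_n(\Sigma)),
\end{equation}
where $\varepsilon\neq0$ does not depend on $\Sigma$.

We have $D^*\gamma_W=0$. This is Kontsevich's computation~\cite{Ko}, which applies unchanged because the coactions on the $e_{ij}$ involve only the forms $\omega_{ij}$. We recall it. Clearly $d\gamma_W=0$. For $j\geq3$, a product of forms $\omega_{ab}$ of degree $3j-4$ has zero integral over $\calF(j)$. Indeed, its graph has a vertex of valence at most two. For valence zero or one the form vanishes for dimension reasons. For valence two, either there is a double edge and the form is zero, or the reflection of this vertex in the midpoint of its two neighbors changes the sign of the integral. So only $c_2$ contributes to $\delta\gamma_W$. In the left coaction it meets $\omega^3=0$. In the right coaction it contracts one edge, and these terms cancel by the IHX relation.

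\subsection{Proof of Proposition~\ref{p:integrals}}
We show that $\gamma_W$ is cohomologous in $\mathcal K$ to a constant.

Give a generator of $C^*(\fq)$ of length $L$ the \emph{defect} $L-1$. Give $v_i$ and $dv_i$ defect zero, and extend additively to monomials. The Chevalley--Eilenberg differential lowers the defect by exactly one. A coaction sends a generator of length $L$ to a sum of generators of the same length and terms of defect zero. Hence $D^*$ does not increase the defect.

We claim that for each $k=2n,\ldots,1,0$ the element $\gamma_W$ is cohomologous to a cocycle concentrated in arities $\leq k$ and of defect $\leq2n-k$. For $k=2n$ we take $\gamma_W$ itself. Suppose that the claim holds for some $k\geq1$, and let $z\in K(k)$ be the antisymmetric representative of the component of arity $k$. It has degree $3k$, and $dz=0$.

The algebras $\Lambda(v_i,dv_i)$ are acyclic and have defect zero. So $z$ differs from a cocycle $z'\in C^*(\fq(k))$ by the differential of an element of defect $\leq2n-k$, and $z'$ also has defect $\leq2n-k$. Regard $C^*(\fq(k))$ as a subalgebra of $C^*(\ft(k))\otimes\R$. The latter has no cohomology in degree $3k>2k-2$, so $z'$ has a primitive there. By homogeneity the primitive can be chosen of defect $\leq2n-k+1$. It then involves only generators of length $\leq2n-k+2$, and so it lies in $C^*(\fq(k))$.

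Thus $z=du$, where $u\in K(k)$ has defect $\leq2n-k+1$. Subtracting $D^*u$ proves the claim for $k-1$.

For $k=0$ we obtain a number $\kappa\in K(\emptyset)=\R$, constructed from $W$ and $\beta$ with no reference to $\Sigma$. Since $f_*m$ is a cycle and $m_0=pt$, formula~\eqref{eq:pairing} gives
\[
\varepsilon\cdot W(I_n(\Sigma))=\kappa.
\]
This holds for every $W$ and for every $\Sigma$ whose class is represented by $\beta$. \qed

\section{Proofs of the main results}\label{s:proofs}

We use the theorem of Kuperberg and Thurston~\cite{KT}, see also~\cite{Les2}; the corresponding statement for the LMO invariant is due to Le~\cite{Le}. It says that $I$ is a universal finite type invariant. That is, the real invariants of degree $\leq n$ are exactly the linear functions of $(1,I_1,\ldots,I_n)$, and different linear functions give different invariants. Moreover $1+\sum I_n=\exp\sum I_n^c$, where the connected part $I^c_n$ of $I_n$ is additive under connected sum.

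Let $\calG$ be the group completion of the monoid of homology spheres. By Theorem~\ref{t:class}, $Z$ extends to a homomorphism on $\calG$.

\begin{proof}[Proof of Theorem~\ref{t:main}]
Consider the two $\Q$-linear maps
\[
z\colon\calG\otimes\Q\to\pi/\pi^{>n},\qquad I^c_{\leq n}\colon\calG\otimes\Q\to\bigoplus_{j\leq n}\calA^c_j\otimes\R,
\]
where $z$ is induced by $Z$. Every element of $\calG\otimes\Q$ is a rational multiple of a difference $\Sigma-\Sigma'$. Suppose that $z(\Sigma)=z(\Sigma')$. For each $j\leq n$ the two spheres have the same class in $\pi_3\Operad_{2j}(\calF,\calQ_j)$ by Proposition~\ref{p:weights}~(i), and so the same $I_j$ by Proposition~\ref{p:integrals}. Hence $\ker z\subset\ker I^c_{\leq n}$.

Put $r=\sum_{j\leq n}\dim\calA^c_j$. By~\eqref{eq:pi} this is the dimension of $\pi/\pi^{>n}$. By universality the image of $I^c_{\leq n}$ spans its target over $\R$. Therefore
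\[
r\geq\dim_\Q\operatorname{im}z\geq\dim_\Q\operatorname{im}I^c_{\leq n}\geq r.
\]
So $z$ is onto, the two kernels are equal, and the image of $I^c_{\leq n}$ is a rational form of its target.

It follows that any linear form composed with $z$ is a linear function of $I^c_{\leq n}$, and so is an additive invariant of degree $\leq n$. It also follows that $z(\Sigma)=z(\Sigma')$ if and only if $I_j(\Sigma)=I_j(\Sigma')$ for all $j\leq n$. In that case all invariants of degree $\leq n$ agree on $\Sigma$ and $\Sigma'$. In particular every additive rational invariant of degree $\leq n$ factors through $z$. These statements together give the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:conseq}]
The pairs $(\calF(k),\partial\calF(k))$ are finite free $\Sigma_k$-complexes, and the spaces $\calF(k)$ are simply connected and of finite type. Induction over the tower of Section~\ref{ss:tower} therefore gives
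\[
\pi_3\Operad_N(\calF,\calF)\otimes\Q\cong\pi_3\Operad_N(\calF,\calF^\Q),\qquad N<\infty.
\]
So (i) follows from Theorem~\ref{t:main} and Proposition~\ref{p:weights}~(ii). The density in (ii) is the first assertion of Theorem~\ref{t:main}.

For each $m$ choose a basis of $\calA^c_m$. These spaces are non-zero, as the $\mathfrak{sl}_2$ weight system shows, so there are infinitely many basis elements in total. For each basis element $a\in\calA^c_m$, Theorem~\ref{t:main} gives $x_a\in\calG$ whose class in $\pi$ lies in $\pi^{>m-1}$ and has a non-zero multiple of $a$ as its leading term. By Proposition~\ref{p:weights}~(ii), $Z_N(x_a)$ is torsion for $2N-1\leq m$. Replacing $x_a$ by a multiple, we may assume that it is zero for these $N$.

For arbitrary integers $n_a$, the sum $\sum_an_aZ_N(x_a)$ is now finite for each $N$. These sums define an element of $\lim_N\pi_3\Operad_N(\calF,\calF)$, which lifts to $\pi_3\Aut(E_3)$ by the Milnor sequence. Taking its image in $\pi$ gives a homomorphism $\prod_a\Z\to\pi$. Suppose that some $n_a$ is non-zero, and let $m$ be the least degree of such an $a$. Since $\pi_{(m+1)}\subset\pi^{>m}$, the image modulo $\pi^{>m}$ can be computed from a finite partial sum. It is a non-trivial combination of the basis elements of $\calA^c_m$. Hence the homomorphism is injective.
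\end{proof}

\end{document}
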